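\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}

\title{The Torelli map kills almost all graph homology}
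\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maps on rational homology induced by sending a curve to its Jacobian. The link $\Delta_g$ of the tropical moduli space of curves has homology of dimension at least $(cg)^g$ in large even genus. We prove that the tropical Torelli map has rank at most $C^g$ on this homology, so that almost every class lies in its kernel. We prove the same bound, in all weights, for the algebraic Torelli morphism from curves of compact type to $\A_g$. We also prove it for the classes of $\GL_g(\ZZ)$ carried by any family of vector configurations whose minors have linearly many points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta_g$ be the moduli space of tropical curves of genus $g\ge 2$ and total length $1$. It is the boundary complex of $\M_g$ \cite{acp}. Its reduced rational homology is the top-weight cohomology of $\M_g$, and is also the homology of Kontsevich's commutative graph complex \cite{cgp1}. The known constructions of classes account for exponential growth in $g$. On the other hand, Borinsky's calculation of the Euler characteristic \cite{borinsky} shows that
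\begin{equation}\label{eq:borinsky}
\dim \Ht_*(\Delta_g;\QQ)\ \ge\ (cg)^g \qquad\text{for all large even } g,
\end{equation}
for a constant $c>0$. One would like to know where the remaining classes can be detected.

A natural place to look is the moduli space of abelian varieties. Let $Y_g$ be the space of positive definite quadratic forms in $g$ variables, up to scaling and the action of $\GL_g(\ZZ)$. The Borel--Moore homology of $Y_g$ governs the top-weight cohomology of $\A_g$ \cite{bbcmmw}, and these groups form a Hopf algebra under direct sum \cite{amp,bcgp}. Tropical Jacobians \cite{bmv} relate this algebra to graph homology. The comparison has been used to carry the Grothendieck--Teichm\"uller classes over to $\GL_g(\ZZ)$; see \cite{bcgp,bpp,pw}.

To state our results, recall that the bridge locus in $\Delta_g$ is contractible. This was proved by Chan in genus $2$ \cite{chan} and by Chan--Galatius--Payne in general \cite{cgp2}. Curves in the bridge locus have decomposable Jacobians, so one obtains a Torelli homomorphism
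$$\tau_g\colon \Ht_*(\Delta_g;\QQ)\longrightarrow H^{\BM}_*(Y_g^{\ind};\QQ),$$
where $Y_g^{\ind}\subset Y_g$ is the open set of indecomposable forms. There is also a proper Torelli map $t_g\colon\Delta_g^\circ\to Y_g$ on the locus of bridgeless curves without vertex weights. Both are described in Section~\ref{s:torelli}.

\begin{thm}\label{t:1}
There is a constant $C$ such that, for all $g\ge2$, the homomorphisms $\tau_g$ and
$$(t_g)_*\colon H_*^{\BM}(\Delta_g^\circ;\QQ)\to H_*^{\BM}(Y_g;\QQ)$$
have rank at most $C^g$, summed over all degrees. Thus, for large even $g$,
$$\frac{\dim\ker\tau_g}{\dim \Ht_*(\Delta_g;\QQ)}\ \ge\ 1-\Big(\frac{C}{cg}\Big)^{g}.$$
\end{thm}

This phenomenon is not confined to top weight. Let $\M_g^{\ct}$ be the moduli space of complex curves of compact type. The Torelli morphism $\M_g^{\ct}\to\A_g$ is proper.

\begin{thm}\label{t:2}
There is a constant $C$ such that, for all $g\ge 2$, the Torelli pullback and pushforward
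$$H^*_c(\A_g;\QQ)\to H^*_c(\M_g^{\ct};\QQ),\qquad H^*(\M_g^{\ct};\QQ)\to H^*(\A_g;\QQ)$$
have rank at most $C^g$, summed over all degrees.
\end{thm}

For comparison, the Euler characteristic of $\M_g$ has absolute value $g^{2g+o(g)}$ \cite{hz}.

Theorem~\ref{t:1} uses very little about graphs. Call a configuration of vectors in a lattice \emph{$a$-sparse} if each of its minors of rank $r$ has at most $ar$ points (Definition~\ref{d:sparse}). The edges of a graph give a $3$-sparse configuration.

\begin{thm}\label{t:3}
For each integer $a\ge1$ there is a constant $C_a$ such that, for all $g$, the classes in $H_*^{\BM}(Y_g;\QQ)$ represented by cycles of $a$-sparse configurations form a space of dimension at most $C_a^g$.
\end{thm}

These bounds are not obtained by counting cells, since the tropical Jacobians fill a factorial number of them. Nor do we bound the target. In degrees up to $3g$, the homology of $Y_g$ can receive contributions from cusp forms on $\GL_r$ with $r$ of order $\sqrt g$, and no exponential bound on these is available. We use instead that the dimension of the Jacobian locus is linear in the genus, and that it stays linear in every Levi factor at the boundary. There are three intermediate results.
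\begin{itemize}
\item The compactly supported cohomology of $Y_g$ and of $\A_g$ has a finite model. It is spanned by products of cochains, indexed by \emph{ordinary} cohomology classes of Levi factors (Proposition~\ref{p:model}).
\item Jacobians project to a set of dimension $O(r)$ in each Levi factor of rank $r$ (Lemmas~\ref{l:trop} and~\ref{l:alg}). So a product integrates to zero as soon as one of its factors has large degree.
\item In degrees $O(r)$, the ordinary cohomology of $\GL_r(\ZZ)$ and $\Sp_{2r}(\ZZ)$ is at most exponential in the rank and the weight (Proposition~\ref{p:low}).
\end{itemize}

The main technical inputs are Franke's theorem \cite{franke} and the description of the discrete automorphic spectrum. For $\GL_r$ the latter is due to M\oe glin--Waldspurger \cite{mw}. For $\Sp_{2r}$ it is Arthur's classification \cite{arthur}, and Theorem~\ref{t:2} inherits the dependence of that book on the stabilization of the twisted trace formula. Theorems~\ref{t:1} and~\ref{t:3} do not use Arthur's work. Our methods do not construct the classes in the kernel of $\tau_g$ or determine their degrees; those questions remain open.

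The paper is arranged as follows. Section~\ref{s:torelli} defines the Torelli maps, and Section~\ref{s:sparse} reduces Theorem~\ref{t:1} to Theorem~\ref{t:3}. The three results above are proved in Sections~\ref{s:model}, \ref{s:boundary} and~\ref{s:low}. We combine them in Section~\ref{s:main}.

Several ideas come from earlier work. The coproduct in Section~\ref{s:sparse} is a lattice version of the restriction--contraction coproduct on matroids \cite{schmitt}, and is parallel to those in \cite{amp,bcgp}. Parabolic induction is treated as a product in \cite{ksv}, and Section~\ref{s:model} applies the usual construction of a minimal model to such a product. Brown extended the tropical Torelli map to bordifications in \cite{brown}; we prove the smooth version that we need. The estimate~\eqref{eq:half} on lengths of Weyl group elements is as in Li--Schwermer \cite{ls}.

\section{The Torelli maps}\label{s:torelli}

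From now on homology has coefficients in $\CC$. This does not affect ranks.

\subsection{Tropical curves and their Jacobians}
A point of $\Delta_g$ is a stable vertex-weighted metric graph of genus $g$ and total length $1$. The {\bf bridge locus} $\Delta_g^{\br}$ is the closure of the set of curves with a bridge. It is contractible \cite[Theorem 1.1]{cgp2}. Its complement consists of the graphs with all weights zero and no cut vertex \cite[Lemma 3.2]{chan}, where the base of a loop counts as a cut vertex. This complement is open in the locus $\Delta_g^\circ$ of bridgeless graphs with all weights zero.

The homology $H_*^{\BM}(\Delta_g^\circ)$ is computed by a cellular complex. Its generators are the graphs occurring in $\Delta_g^\circ$, with an ordering of the edges up to sign. Its differential is the alternating sum of contractions of nonloop edges. The quotient by graphs with a cut vertex computes $H_*^{\BM}(\Delta_g\setminus\Delta_g^{\br})=\Ht_*(\Delta_g)$.

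An edge $e$ of a graph $G$ defines a class $x_e\in H^1(G;\ZZ)$ up to sign. The {\bf Jacobian} of $G$ with edge lengths $l(e)$ is the quadratic form
$$\textstyle\sum_e l(e)\,x_e^2$$
on $H_1(G;\RR)$. This defines $t_g\colon\Delta_g^\circ\to Y_g$. The map is proper; this is well known, and it also follows from Lemma~\ref{l:trop}.

\subsection{The homomorphism $\tau_g$}
A form is {\bf decomposable} if its lattice is an orthogonal sum of two nonzero sublattices. The indecomposable forms make up an open set $Y_g^{\ind}\subset Y_g$. A graph in $\Delta_g^\circ$ with a cut vertex has a decomposable Jacobian, so $t_g^{-1}(Y_g^{\ind})$ is an open subset of $\Delta_g\setminus\Delta_g^{\br}$. We define $\tau_g$ by restricting to this open subset and then pushing forward along $t_g$.

\section{Graph homology is carried by sparse configurations}\label{s:sparse}

A {\bf configuration} $x$ is a lattice $L$ together with a finite family $(x_e)_{e\in E}$ of nonzero vectors that spans $L_\QQ$. Each vector is taken up to sign. The {\bf rank} of $x$ is the rank of $L$. A {\bf flat} is a subspace of $L_\QQ$ spanned by some of the vectors.

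\begin{definition}\label{d:sparse}
Let $F\subset F'$ be flats. The {\bf points} of the minor $F'/F$ are the lines in $F'/F$ spanned by the images of the vectors $x_e\in F'\setminus F$. The configuration is {\bf $a$-sparse} if every minor $F'/F$ has at most $a\dim(F'/F)$ points.
\end{definition}

Let $\cC^a$ be spanned by the isomorphism classes of $a$-sparse configurations with $E$ ordered, where a reordering acts by its sign. Grade it by $|E|$. Let $d x$ be the alternating sum of the deletions $x\setminus e$, over those $e$ for which the remaining vectors still span $L_\QQ$.

A configuration of rank $g$ gives a simplex of forms $\sum l(e)x_e^2$. The positive definite part of this simplex maps properly to $Y_g$. So a cycle in $\cC^a$ of rank $g$, with $m$ vectors, has a class in $H^{\BM}_{m-1}(Y_g)$. These are the classes in Theorem~\ref{t:3}.

\begin{lemma}\label{l:graphs}
Sending a bridgeless graph $G$ to $(H^1(G;\ZZ),(x_e))$ defines a chain map from the cellular complex of $\Delta_g^\circ$ to $\cC^3$.
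\end{lemma}

\begin{proof}
The vector $x_e$ vanishes exactly when $e$ is a bridge, and it lies outside the span of the others exactly when $e$ is a loop. Contracting a nonloop edge deletes its vector. So only sparsity needs proof.

Given flats $F\subset F'$, contract the edges with $x_e\notin F'$ and delete those with $x_e\in F$. The resulting graph $G'$ has $H^1(G';\QQ)=F'/F$, and its edges give the points of the minor. Deleting bridges and suppressing vertices of valence $2$ does not change the set of points. Afterwards, a component with first Betti number $s$ has one edge if $s=1$ and at most $3s-3$ edges if $s\ge2$.
\end{proof}

\begin{prop}\label{p:lift}
Every class in the image of $\tau_g$ is the restriction to $Y_g^{\ind}$ of the class of a cycle in $\cC^3$.
\end{prop}

\begin{proof}
For a flat $F$, let $x|F$ consist of the vectors that lie in $F$, in the lattice $L\cap F$. Let $x/F$ consist of the images of the other vectors in $L/(L\cap F)$. These operations preserve sparsity, and so does direct sum. With direct sum as product, and with coproduct
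$$\textstyle x\longmapsto\sum_F\pm\,(x|F)\otimes(x/F),$$
the space $\cC^3$ is a connected graded-commutative bialgebra. The signs are those of the shuffles of $E$.

The differential is a derivation. It is also a coderivation. Indeed, suppose that $x\setminus e$ still spans. A flat of $x\setminus e$ is a flat $F$ of $x$ that either does not contain $x_e$, or contains $x_e$ and is spanned without it. In the coproduct of $dx$, flats of the first kind give the terms $(x|F)\otimes d(x/F)$. Those of the second kind give the terms $d(x|F)\otimes(x/F)$.

Let $\eta$ be the convolution logarithm of the identity of $\cC^3$, which is the first Eulerian idempotent \cite[\S4.5]{loday}. It commutes with $d$. Since $\cC^3$ is commutative, $\eta$ kills the ideal $J$ of products of elements of positive degree. In positive degrees, $\eta$ is congruent to the identity modulo $J$.

A class in $\Ht_*(\Delta_g)$ is represented by a combination of graphs without cut vertices, whose boundary consists of graphs with cut vertices. Its image $z\in\cC^3$ therefore has $dz\in J$. Hence $d\eta(z)=\eta(dz)=0$. Moreover $\eta(z)-z\in J$ is supported on decomposable forms. So $\eta(z)$ is the required cycle.
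\end{proof}

Lemma~\ref{l:graphs}, Proposition~\ref{p:lift} and~\eqref{eq:borinsky} show that Theorem~\ref{t:3} implies Theorem~\ref{t:1}.

\section{A finite model built from the Levi factors}\label{s:model}

\subsection{The Borel--Serre faces}
Let $G$ be $\GL_r$ or $\Sp_{2r}$; in both cases we call $r$ the rank. Let $X(G)$ be the space of positive definite $r\times r$ matrices up to scaling in the first case, and the Siegel upper half space in the second. Let $\ov X(G)$ be its Borel--Serre bordification \cite{bs}. This is a manifold with corners on which $G(\QQ)$ acts.

The standard parabolic subgroups are indexed by sets $I$ of simple roots. Here $I\subset\{1,\dots,r-1\}$ for $\GL_r$ and $I\subset\{1,\dots,r\}$ for $\Sp_{2r}$. The group $P_I$ stabilizes the standard subspaces, isotropic in the symplectic case, whose dimensions lie in $I$. Write
$$P_I=N_I\rtimes M_I,\qquad M_I=G_1\times\dots\times G_k,\qquad k=|I|+1.$$
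Each $G_i$ is a general linear group, except that in the symplectic case $G_k$ is symplectic, possibly of rank $0$. The ranks $r_i$ of the $G_i$ add up to $r$.

The closed face of $\ov X(G)$ attached to $P_I$ is
\begin{equation}\label{eq:face}
\ov e_I= N_I(\RR)\times \ov X(G_1)\times\dots\times\ov X(G_k).
\end{equation}
Its own faces come from the faces of the factors. The closed faces of type $I$ are disjoint, and $G(\ZZ)$ permutes them transitively.

Let $V=V_\lambda$ be an irreducible algebraic representation of $G$, and let $\n_I$ be the Lie algebra of $N_I$. Kostant's theorem \cite{kostant} says that
\begin{equation}\label{eq:kostant}
H^*(\n_I;V)=\bigoplus_{w\in W^I}V_w,\qquad V_w=V_{w,1}\boxtimes\dots\boxtimes V_{w,k}.
\end{equation}
Here $W^I$ is the set of minimal coset representatives in the Weyl group. The $M_I$-module $V_w$ lies in degree $\ell(w)$ and has highest weight $w(\lambda+\rho)-\rho$. It occurs exactly once in $\bigwedge\n_I^*\otimes V$, so we may regard it as a subspace of cocycles there. We extend all constructions to reducible $V$ by additivity.

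\subsection{Cochains and their products}
Let $\Omega_I(V)$ be the complex of smooth $P_I(\ZZ)$-equivariant $V$-valued forms on $\ov e_I$. Introduce anticommuting symbols $\eps_j$ of degree $1$, and let $\eps_I$ be their ordered product over $I$. Define
$$T(\Sp_{2r};V)=\bigoplus_I\eps_I\,\Omega_I(V),\qquad T(\GL_r;V)=\bigoplus_I\eps_I\eps_r\,\Omega_I(V).$$
The differential is $D=d+\sum_j\eps_j\operatorname{res}_j$, where $\operatorname{res}_j$ restricts from $\ov e_I$ to $\ov e_{I\cup\{j\}}$. The forms with compact support in $G(\ZZ)\backslash X(G)$ give a subcomplex of the summand $I=\emptyset$.

For each $I$ there is a product
$$\mu_I\colon\bigoplus_{w\in W^I}T(G_1;V_{w,1})\otimes\dots\otimes T(G_k;V_{w,k})[-\ell(w)]\longrightarrow T(G;V).$$
To define it, take forms on faces of the $\ov X(G_i)$. Their external product has values in $V_w\subset\bigwedge\n_I^*\otimes V$. Identify the latter space with the $N_I(\RR)$-equivariant $V$-valued forms on $N_I(\RR)$. By~\eqref{eq:face}, we obtain an equivariant form on a face of $\ov e_I$. The symbols $\eps$ of the $i$th factor have their indices shifted by $r_1+\dots+r_{i-1}$ and are then multiplied. Signs follow the Koszul rule.

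The map $\mu_I$ is a chain map, since $V_w$ consists of cocycles and the faces of $\ov e_I$ come from its factors. The products are also associative: applying products inside the $G_i$ and then $\mu_I$ gives $\mu_J$ for the corresponding $J\supset I$. Indeed, both constructions give $N_J(\RR)$-equivariant forms, by means of an $M_J$-equivariant embedding of
$$H^*(\n_J/\n_I;H^*(\n_I;V))\cong H^*(\n_J;V)$$
in $\bigwedge\n_J^*\otimes V$. By multiplicity one, the two embeddings have the same image. We use this common image to identify their domains.

\subsection{The model}
Let $U(G;V)=H^*(G(\ZZ);V)$, with degrees raised by $1$ if $G=\GL_r$. Put
$$F(G;V)=\bigoplus_I\bigoplus_{w\in W^I}U(G_1;V_{w,1})\otimes\dots\otimes U(G_k;V_{w,k})[-\ell(w)].$$
Concatenation gives associative products on these spaces, of the same shape as the $\mu_I$.

\begin{prop}\label{p:model}
There are differentials on the spaces $F(G;V)$ and quasi-isomorphisms $\phi\colon F(G;V)\to T(G;V)$, natural in $V$, such that
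\begin{equation}\label{eq:mult}
\phi(u_1\otimes\dots\otimes u_k)=\mu_I\big(\phi(u_1)\otimes\dots\otimes\phi(u_k)\big).
\end{equation}
\end{prop}

\begin{proof}
Let $F^+\subset F(G;V)$ and $T^+\subset T(G;V)$ be the sums of the terms with $I\ne\emptyset$. We induct on $\dim G$, and we require three further properties:
\begin{enumerate}
\item the differential is a derivation for the products;
\item it sends $U(G;V)$ into $F^+$;
\item for $u\in U(G;V)$, the element $\phi(u)$ is congruent modulo $T^+$ to a closed form representing $u$.
\end{enumerate}

The induction hypothesis, property (1) and~\eqref{eq:mult} determine the differential and the map $\phi$ on $F^+$. Associativity shows that $\phi\colon F^+\to T^+$ is a chain map. We claim that it is a quasi-isomorphism. Filter both sides by $|I|$. By (2) and (3), the map on the cohomology of the graded piece indexed by $I$ is, up to a shift,
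$$\bigoplus_{w\in W^I}\ \bigotimes_i H^*(G_i(\ZZ);V_{w,i})[-\ell(w)]\longrightarrow H^*(\Omega_I(V)).$$
The space $P_I(\ZZ)\backslash\ov e_I$ fibers over $\prod_iG_i(\ZZ)\backslash\ov X(G_i)$, with fiber the nilmanifold $N_I(\ZZ)\backslash N_I(\RR)$. By the theorem of Nomizu and van Est, the forms in $\bigoplus_wV_w$ represent exactly the cohomology of the fiber. The Leray spectral sequence and the K\"unneth formula now show that the displayed map is an isomorphism. This proves the claim.

Let $V$ be irreducible, and let $u$ run through a homogeneous basis of $U(G;V)$. Choose a closed form $\omega$ on $\ov X(G)$ representing $u$. Then $D\omega$ is a cocycle in $T^+$. By the claim, $D\omega=\phi(y)+D\xi$ for a cocycle $y\in F^+$ and an element $\xi\in T^+$. Set
$$du=y,\qquad \phi(u)=\omega-\xi.$$
Now $\phi$ is a chain map. It is a quasi-isomorphism on $F^+$ and on the quotient by $F^+$, and so on all of $F(G;V)$. Algebraic representations are semisimple, so the choices made for irreducible $V$ extend naturally to all $V$.
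\end{proof}

\section{Jacobians are small in every Levi factor}\label{s:boundary}

We first recall the corner charts of $\ov X(G)$. Write a positive definite matrix as
$$Q=n\,\diag(d_1,\dots,d_g)\,n^T,\qquad n\text{ upper unitriangular}.$$
For $\GL_g$, the coordinates are $n$ and $y_j=(d_{j+1}/d_j)^{1/2}$. For $\Sp_{2g}$, at the point $R+iQ$, we add the coordinates $R$ and $y_g=1/d_g$. The chart is obtained by allowing $y_j=0$, and its translates under $G(\QQ)$ cover $\ov X(G)$. It meets $\ov e_I$ in the set where $y_j=0$ for $j\in I$. There the components in the factors $\ov X(G_i)$ are read off from the diagonal blocks.

\subsection{Configurations}
Let $x$ be an $a$-sparse configuration of rank $g$, and identify $L$ with $\ZZ^g$. Consider the map
$$\textstyle f\colon\RR_{>0}^E/\RR_{>0}\to X(\GL_g),\qquad s\longmapsto Q=\sum_es_e^2\,x_ex_e^T.$$
We compactify its source to the permutohedron $\Pi_E$. Each ordering $e_1,\dots,e_m$ of $E$ gives a chart $[0,\infty)^{m-1}$ of $\Pi_E$, with coordinates $v_j=s_{e_{j+1}}/s_{e_j}$. The facets correspond to the nonempty proper subsets $S\subset E$, with $v_j=0$ corresponding to $\{e_1,\dots,e_j\}$. The facet of $S$ is $\Pi_S\times\Pi_{E\setminus S}$. General faces correspond to chains of subsets. The {\bf rank} of $S$ is the dimension of the span of its vectors.

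\begin{lemma}\label{l:trop}
The map $f$ extends smoothly to $\Pi_E\to\ov X(\GL_g)$, with the following properties.
\begin{enumerate}
\item If $S$ has rank less than $g$, then its facet maps into the closed face attached to the span of $S$.
\item If $S$ has rank $g$, then on its facet $f$ is the projection to $\Pi_S$, followed by the map for the configuration $(x_e)_{e\in S}$.
\item Let $S_1\subset\dots\subset S_{k-1}$ have distinct ranks less than $g$, and let $I$ be the set of these ranks. On the corresponding closed face of $\Pi_E$, the component of $f$ in each factor $\ov X(G_i)$ of~\eqref{eq:face} has differential of rank at most $ar_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the chart of an ordering. Let $b_1,\dots,b_g\in E$ be the elements whose vectors are not in the span of the earlier ones. After applying an element of $\GL_g(\QQ)$, we may assume that $x_{b_1},\dots,x_{b_g}$ is the standard basis. Put $K=\diag(s_{b_1}^2,\dots,s_{b_g}^2)$ and $B=QK^{-1}$, so that
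\begin{equation}\label{eq:B}
\textstyle B_{pq}=\sum_e(s_e/s_{b_q})^2\,x_{e,p}\,x_{e,q}.
\end{equation}
If $x_{e,q}\ne0$, then $e$ does not precede $b_q$. So $B$ is polynomial in the coordinates $v_j$.

Since $Q-K$ is positive semidefinite, each principal minor of $Q$ is at least the corresponding minor of $K$. Thus all principal minors of $B$ are at least $1$. Now
$$B=n\cdot\big(\diag(d_1,\dots,d_g)\,n^TK^{-1}\big)$$
is the factorization of $B$ into an upper unitriangular and a lower triangular matrix. The entries of the two factors are rational functions of $B$ with principal minors as denominators. Hence $n$ extends smoothly to the whole chart, and each $d_j/s_{b_j}^2$ extends to a smooth positive function.

It follows that $y_j$ is $s_{b_{j+1}}/s_{b_j}$ times a smooth positive function. So $f$ extends smoothly, and $y_j$ vanishes exactly on the facets of rank $j$. This proves (1). Part (2) holds by taking limits in the formula for $Q$.

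For (3), put $S_0=\emptyset$ and $S_k=E$, and let $F_i$ be the span of $S_i$. Take an interior point of the face. If $q$ lies in the $i$th block, only the terms with $e\in S_i\setminus S_{i-1}$ survive in~\eqref{eq:B}. So $B$ is block upper triangular, and its factorization restricts to the factorization of each diagonal block. The $i$th component of $f$ is therefore the class of
$$\textstyle\sum_{e\in S_i\setminus S_{i-1}}s_e^2\,\ov x_e\,\ov x_e^T,$$
where $\ov x_e$ is the image of $x_e$ in $F_i/F_{i-1}$. This form lies in the linear span of the squares of the points of the minor $F_i/F_{i-1}$. That span has dimension at most $ar_i$. The bound on the rank follows on the interior of the face, and then on the closed face by continuity.
\end{proof}

\subsection{Algebraic curves}
Let $\Sigma$ be a stable curve of genus $g$, and let $E$ be its set of nonseparating nodes. On the deformation space of $\Sigma$, write the smoothing parameter of $e\in E$ as $q_e=\exp(-2\pi s_e^2+2\pi i\theta_e)$.

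Take the real oriented blowup of $\ov\M_g$ along the branches $q_e=0$, use the functions $1/s_e$ as boundary coordinates, and blow up all corners. The result is a compact orbifold with corners $\widetilde\M$, whose interior is $\M_g^{\ct}$. Each ordering of $E$ gives a chart. Its coordinates are the $\theta_e$, the other deformation parameters, and
$$v_j=s_{e_{j+1}}/s_{e_j}\quad(j<m),\qquad v_m=1/s_{e_m}.$$
Multiplying $q_e$ by a holomorphic unit multiplies $s_e$ by a smooth positive function, so these charts are compatible. Locally, the facets correspond to the nonempty subsets $S\subset E$. The rank of $S$ is the dimension of the span of its vanishing cycles.

\begin{lemma}\label{l:alg}
The Torelli morphism extends to a smooth orbifold map $f\colon\widetilde\M\to\Sp_{2g}(\ZZ)\backslash\ov X(\Sp_{2g})$. The facet of $S$ maps into the closed face attached to the span of its vanishing cycles. On the closed face of a chain of subsets with distinct ranks, the component of $f$ in each factor $\ov X(G_i)$ has differential of rank at most $6r_i$.
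\end{lemma}

\begin{proof}
It suffices to work near the points above $\Sigma$, where $v_m=0$. The vanishing cycles $x_e$ span an isotropic subspace, of dimension $h$ say. They form the configuration of the dual graph of $\Sigma$ with its bridges contracted. This is $3$-sparse by the proof of Lemma~\ref{l:graphs}. In a suitable symplectic basis, the period matrix is
$$\textstyle \sum_{e\in E}(\theta_e+is_e^2)\,x_ex_e^T+Z_0,$$
where $Z_0$ is holomorphic on the deformation space and the $x_e$ lie in the span of the first $h$ coordinate vectors. When all $q_e$ vanish, the lower right block $Z_0'$ of $Z_0$, of size $g-h$, is the period matrix of the normalization. See \cite[Chapter III]{fay} and \cite{namikawa}.

Choose $b_1,\dots,b_h$ as before, and make their vectors the first $h$ coordinate vectors. Let $Q$ be the imaginary part of the period matrix. Put $K=\diag(s_{b_1}^2,\dots,s_{b_h}^2,1,\dots,1)$ and $B=QK^{-1}$. Then $B$ is smooth, and so is the real part of the period matrix.

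Along $v_m=0$, the matrix $B$ is block upper triangular. Its diagonal blocks are the matrix~\eqref{eq:B} and the positive definite matrix $\operatorname{Im}Z_0'$. So its principal minors are positive nearby, and the proof of Lemma~\ref{l:trop} applies. It gives the smooth extension, the assertion about facets, and the bound $3r_i$ in each general linear factor.

At an interior point of a face, the last subset of the chain consists of all the nonseparating nodes of the underlying curve. So the component in the symplectic factor is $Z_0'$. This is a product of Jacobians of total genus $r_k$. Such products form a locus of complex dimension at most $3r_k$, which gives the remaining bound.
\end{proof}

\section{Cohomology in linear degrees is at most exponential}\label{s:low}

For a weight $\lambda=(\lambda_1,\dots,\lambda_r)$, write $|\lambda|=\sum|\lambda_i|$.

\begin{prop}\label{p:low}
For each $b\ge1$ there is a constant $C$ such that, for $G=\GL_r$ or $\Sp_{2r}$ and all $r$ and $\lambda$,
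$$\sum_{j\le br}\dim H^j(G(\ZZ);V_\lambda)\ \le\ C^{\,r+|\lambda|}.$$
\end{prop}

Let $h^j(G;V)$ be the dimension of the $j$th $(\mathfrak g,K)$-cohomology of the discrete spectrum, with coefficients in $V$. The spectrum is that of $\SL_r(\ZZ)\backslash\SL_r(\RR)$ or of $\Sp_{2r}(\ZZ)\backslash\Sp_{2r}(\RR)$. We will use three standard facts.
\begin{enumerate}
\item[(a)] If $h^j(G;V)\ne0$, then $V$ is self-dual on the derived group \cite[II.6.12]{bw}.
\item[(b)] Let $A_{\mathfrak q}(\lambda)$ be a cohomological representation, attached to a Levi subgroup $H$. Its cohomology is that of the compact dual of the symmetric space of $H$, shifted by half the codimension of that symmetric space in $X(G)$ \cite{vz}.
\item[(c)] Call a unitary cuspidal representation of $\GL_n$ \emph{regular} if it has level one and trivial central character, and its infinitesimal character has distinct entries with integer differences. Its archimedean component is then tempered, and is cohomological for $\SL_n(\RR)$ \cite[Lemmes 3.14 and 4.9]{clozel}.
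\end{enumerate}
Cuspidal cohomology injects into $H^*(\SL_n(\ZZ);V)$ \cite{borel}, which has dimension $O(\dim V)$ for fixed $n$. So (c) has the following consequence.
\begin{enumerate}
\item[(d)] For fixed $n$, the number of regular cuspidal representations whose infinitesimal character has entries of size at most $N$ is bounded by a polynomial in $N$.
\end{enumerate}

\begin{lemma}\label{l:gl}
For fixed $r$, the sum $\sum_jh^j(\GL_r;V_\lambda)$ is bounded by a polynomial in $|\lambda|$. For all $r$ and $\lambda$, we have $\sum_{j<r^2/8}h^j(\GL_r;V_\lambda)\le2^r$.
\end{lemma}

\begin{proof}
By \cite{mw}, the discrete spectrum is multiplicity free, and its constituents are the Speh representations $\pi[p]$. Here $r=np$ and $\pi$ is cuspidal on $\GL_n$. If $\pi[p]$ has level one and has cohomology with coefficients in $V_\lambda$, then $\pi$ is regular, with entries of size $O(r+|\lambda|)$. The archimedean component of $\pi[p]$ is then the cohomological representation attached to
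$$H=\GL_p(\CC)^{n/2}\qquad\text{or}\qquad H=\GL_p(\CC)^{(n-1)/2}\times\GL_p(\RR),$$
according to the parity of $n$ \cite{speh}. The first assertion now follows from (b) and (d).

Including the central directions, the symmetric space of $H$ has dimension at most $r(p+1)/2$, and that of $\GL_r(\RR)$ has dimension $r(r+1)/2$. If $n\ge2$, then by (b) the cohomology lies in degrees at least $r(r-p)/4\ge r^2/8$. If $n=1$, then $\pi[p]$ is trivial. Its contribution is at most the total Betti number of $\mathrm{SU}(r)/\mathrm{SO}(r)$, which is at most $2^r$.
\end{proof}

\begin{lemma}\label{l:sp}
For each $b$ there is a constant $C$ such that, for all $r\ge1$ and all $\lambda$,
$$\textstyle\sum_{j\le br}h^j(\Sp_{2r};V_\lambda)\le C\,2^r(r+|\lambda|)^C.$$
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5.2]{arthur} and \cite{amr}, the constituents with the infinitesimal character of $V_\lambda$ are grouped by parameters
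$$\psi=\pi_0[p_0]\oplus\pi_1[p_1]\oplus\cdots,\qquad \textstyle\sum_i n_ip_i=2r+1.$$
Here $\pi_i$ is a self-dual regular cuspidal representation of $\GL_{n_i}$, with entries of size at most $r+|\lambda|$, and $n_0p_0$ is the only odd term. The constituents attached to $\psi$ belong to its Adams--Johnson packet, and each member of the packet occurs at most once. Write $p_0=2(r-s)+1$. The members are the cohomological representations attached to the groups
$$\textstyle H=\Sp_{2(r-s)}(\RR)\times\prod_j\mathrm U(\alpha_j,\beta_j),\qquad\sum_j(\alpha_j+\beta_j)=s,$$
where the sums $\alpha_j+\beta_j$ are determined by $\psi$.

By (b), each member has cohomology of total dimension at most $2^r$. This cohomology lies in degrees at least
$$\frac{r(r+1)-(r-s)(r-s+1)}{2}-\frac{s^2}{4}\ \ge\ \frac{rs}{4}.$$
So only parameters with $s\le4b$ contribute, and their packets have bounded size.

If $n_0=1$, then $\pi_0$ is trivial and the other summands have total dimension $2s$. If $n_0\ge3$, then $p_0\le s$ and so $2r+1\le3s$. In either case, $\psi$ is determined by boundedly many cuspidal representations of bounded rank, together with boundedly many further choices. Now apply (d).
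\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:low}]
For bounded $r$, the cohomology has dimension $O(\dim V_\lambda)$. So we may assume that $r$ is large in terms of $b$.

For $w\in W^I$, put $\nu=w(\lambda+\rho)$. Let $\nu_0$ be the component of $\nu$ orthogonal to the roots of $M_I$. Franke's filtration of the space of automorphic forms \cite[Theorems 14, 18 and 19]{franke} gives
\begin{equation}\label{eq:franke}
\dim H^j(G(\ZZ);V_\lambda)\le\sum_I\sum_w\ \sum_{j_1+\dots+j_k=j-\ell(w)}\ \prod_ih^{j_i}(G_i;V_{w,i}),
\end{equation}
where $w$ runs over the elements of $W^I$ with $\langle\nu_0,\alpha\rangle\le0$ for every root $\alpha$ of $\n_I$.

Consider a nonzero term. Let $w_0$ be the longest element of the Weyl group of $M_I$. It permutes the roots of $\n_I$, and by (a) we have $\nu+w_0\nu=2\nu_0$. Hence $\langle\nu,\alpha\rangle+\langle\nu,w_0\alpha\rangle\le0$ for each root $\alpha$ of $\n_I$. Since $\nu$ is regular, one of these two numbers is negative. The length of $w$ is the number of roots of $\n_I$ that pair negatively with $\nu$. Therefore
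\begin{equation}\label{eq:half}
\ell(w)\ge\tfrac12\dim\n_I.
\end{equation}

Single out one factor of $M_I$: a factor of largest rank if $G=\GL_r$, and the symplectic factor if $G=\Sp_{2r}$. Let $r'$ be its rank. In both cases $\dim\n_I\ge r(r-r')/2$. So if $j\le br$, then~\eqref{eq:half} gives $r-r'\le4b$.

It follows that the number of pairs $(I,w)$ that contribute is polynomial in $r$. The highest weight of each $V_w$ has size polynomial in $r+|\lambda|$. The factors other than the distinguished one are general linear groups, bounded in number and in rank. By Lemma~\ref{l:gl}, they contribute a polynomial in $r+|\lambda|$.

The distinguished factor occurs in degree at most $br\le2br'$, which is less than $r'^2/8$ for large $r$. By Lemmas~\ref{l:gl} and~\ref{l:sp}, it contributes at most $2^r$ times a polynomial in $r+|\lambda|$. All these polynomials depend only on $b$, so the proposition follows from~\eqref{eq:franke}.
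\end{proof}

\section{The Torelli maps have at most exponential rank}\label{s:main}

Let $G$ be $\GL_g$ or $\Sp_{2g}$. We work with smooth chains, and we identify two chains if all forms have the same integral on them. Define signs by $\eps_j\eps_I=\sigma(j,I)\,\eps_{I\cup\{j\}}$.

\begin{definition}\label{d:small}
An {\bf $a$-small cycle} is a family of chains $Z_I$ on the spaces $P_I(\ZZ)\backslash\ov e_I$ with the following properties.
\begin{enumerate}
\item $\partial Z_I=\sum_{j\notin I}\sigma(j,I)\,Z_{I\cup\{j\}}$.
\item Whenever $I\subset J$, the projection of $Z_J$ to each factor $\ov X(G_i)$ of $\ov e_I$ has differential of rank at most $ar_i$.
\end{enumerate}
Its class in $H_*^{\BM}(G(\ZZ)\backslash X(G))$ is that of the relative cycle $Z_\emptyset$.
\end{definition}

\begin{prop}\label{p:small}
For each integer $a\ge1$ there is a constant $C_a$ such that the classes of $a$-small cycles form a space of dimension at most $C_a^g$.
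\end{prop}

\begin{proof}
By (2) with $I=\emptyset$, we need only consider cycles with $\dim Z_\emptyset\le ag$. Such a cycle defines a functional on $T(G;\CC)$, which sends the element with components $\alpha_I$ to
$$Z(\alpha)=\sum_I(-1)^{|I|(|I|+1)/2}\int_{Z_I}\alpha_I.$$
By (1) and Stokes' theorem, this functional vanishes on coboundaries. On compactly supported forms it is integration over $Z_\emptyset$. By Proposition~\ref{p:model}, every cocycle in $T(G;\CC)$ is cohomologous to one in the image of $\phi$. So the class of $Z$ is determined by the functional $Z\circ\phi$ on $F(G;\CC)$.

Consider a tensor $u_1\otimes\dots\otimes u_k$ in the summand of $F(G;\CC)$ indexed by $(I,w)$. If $\ell(w)>ag$, then $Z\circ\phi$ kills it for reasons of degree. Suppose next that some $u_i$ lies in $H^j(G_i(\ZZ);V_{w,i})$ with $j>(a+1)r_i$. The group $G_i$ has at most $r_i$ simple roots, so every component of $\phi(u_i)$ is a form of degree at least $j-r_i>ar_i$. By~\eqref{eq:mult}, each component of $\phi(u_1\otimes\dots\otimes u_k)$ lives on a face $\ov e_J$ with $J\supset I$. It is a sum of wedge products, each having a factor of degree more than $ar_i$ pulled back from a face of $\ov X(G_i)$. By (2), these forms vanish on $Z_J$.

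Thus $Z\circ\phi$ is determined by its values on a fixed subspace, of dimension at most
\begin{equation}\label{eq:count}
\sum_I\ \sum_{\substack{w\in W^I\\ \ell(w)\le ag}}\ \prod_i\ \sum_{j\le(a+1)r_i}\dim H^j(G_i(\ZZ);V_{w,i}).
\end{equation}
It remains to estimate this number. There are at most $2^g$ sets $I$. The length generating function of the Weyl group is a product of at most $g$ polynomials of the form $1+q+\dots+q^d$. So at most $\binom{ag+g}{g}\le2^{(a+1)g}$ elements have length at most $ag$.

Since $V$ is trivial, the highest weight $w\rho-\rho$ of $V_w$ is a sum of $\ell(w)$ roots. Hence $|w\rho-\rho|\le2ag$. Let $C$ be the constant of Proposition~\ref{p:low} for $b=a+1$. Since $\sum r_i=g$, each product in~\eqref{eq:count} is at most $C^{g+2ag}$. So we may take $C_a=2^{a+2}C^{2a+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
We attach an $a$-small cycle to each cycle of rank $g$ in $\cC^a$. Let $x$ be a configuration. The boundary of a face of $\Pi_E$ is obtained by inserting one more subset in its chain. So the cellular boundary operator splits as
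$$\partial=\partial_1+\dots+\partial_g,$$
where $\partial_j$ inserts a subset of rank $j$. Comparing the multisets of ranks in the equation $\partial^2=0$, we find that the $\partial_j$ anticommute and square to zero.

For $I=\{i_1<\dots<i_p\}\subset\{1,\dots,g-1\}$, put
$$Z_I(x)=f_*\,\partial_{i_1}\cdots\partial_{i_p}[\Pi_E].$$
By Lemma~\ref{l:trop}(1), this chain lies in the closed faces of type $I$. By Lemma~\ref{l:trop}(3), these chains satisfy Definition~\ref{d:small}(2). Moreover
$$\textstyle\partial Z_I(x)=\sum_{j\notin I,\ j<g}\sigma(j,I)\,Z_{I\cup\{j\}}(x)+(-1)^p f_*\,\partial_{i_1}\cdots\partial_{i_p}\partial_g[\Pi_E].$$

The last term comes from the facets $\Pi_S\times\Pi_{E\setminus S}$ with $S$ of rank $g$. By Lemma~\ref{l:trop}(2), the map $f$ collapses the second factor, so the facets with $|E\setminus S|\ge2$ contribute zero. The others contribute $\pm Z_I(dx)$. For a cycle $z\in\cC^a$, the chains $Z_I(z)$ therefore form an $a$-small cycle, and its class is the class of $z$. Proposition~\ref{p:small} finishes the proof.
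\end{proof}

As we saw in Section~\ref{s:sparse}, this also proves Theorem~\ref{t:1}.

\begin{proof}[Proof of Theorem~\ref{t:2}]
By duality, both maps have the same rank as the proper pushforward $H_*^{\BM}(\M_g^{\ct})\to H_*^{\BM}(\A_g)$. Its source is $H_*(\widetilde\M,\partial\widetilde\M)$. Represent a class by a smooth relative cycle $z$ transverse to all the faces of $\widetilde\M$.

The boundary of the intersection of $z$ with a face is the signed sum of its intersections with the facets of that face. As in the preceding proof, this boundary splits into anticommuting operators $\partial_1,\dots,\partial_g$ of square zero, according to the rank of the new set of nodes. Put $Z_I=f_*\,\partial_{i_1}\cdots\partial_{i_p}z$ for $I\subset\{1,\dots,g\}$. By Lemma~\ref{l:alg}, these chains form a $6$-small cycle for $\Sp_{2g}$, and its class is the pushforward of $z$. Now apply Proposition~\ref{p:small}.
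\end{proof}

\end{document}
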